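\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\ep}{\varepsilon}
\newcommand{\te}{\theta}
\newcommand{\vt}{\vartheta}
\newcommand{\vp}{\varphi}
\newcommand{\ga}{\gamma}
\newcommand{\pd}{\partial}
\newcommand{\bpsi}{\bar\psi}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
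\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\id}{\mathrm{id}}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\aver}[1]{\langle #1\rangle}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Perpetual confinement without symmetry]{On the perpetual confinement of charged particles in magnetic traps without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a strong static magnetic field in three dimensions holds most of its trapped particles for all time, with no assumption of symmetry, genericity or twist. Let $\ep$ be the scale of the gyroradius, and take any compact set of initial conditions for which adiabatic theory predicts a regular closed drift shell. Outside a set of measure $O(\ep^N)$, for every $N$, these initial conditions lie on invariant three-tori of the full Lorentz equation. For analytic fields the exceptional measure is at most $e^{-c/\ep}$. The result applies to magnetic wells and to non-axisymmetric perturbations of the dipole. No twist condition is needed because the gyration, bounce and drift frequencies are homogeneous of different degrees in the velocity. We also prove perpetual confinement of most passing particles in toroidal fields with sheared flux surfaces.
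\end{abstract}

\maketitle

\section{Introduction}

Place a charged particle in a strong static magnetic field, between two regions where the field is intense enough to reflect it. The basic question of magnetic confinement is whether it stays there forever. Adiabatic theory, as developed by Gardner and by Northrop and Teller \cite{Gardner,NT}, suggests that it does. The particle gyrates around a field line, bounces along it between two mirror points, and drifts slowly across the lines, sweeping a surface called its drift shell. Each of these motions has an approximately conserved action. However, resonances between the motions can change the actions \cite{Chirikov}, and averaging controls them only for a finite time.

Confinement for infinite time was obtained with KAM theory by Arnold \cite{Arnold}, for axially symmetric traps, and by Braun \cite{Braun}, for the dipole model of the Van Allen belts. See also \cite{Truc} for a symmetric linear field, and \cite{Castilho,AB} for magnetic fields on surfaces. In all these works the problem reduces to two degrees of freedom, and a twist condition is assumed or checked. A different mechanism appears in \cite{EP}, where special confining fields are built from barriers with rotationally symmetric collars.

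Minimum-$B$ mirrors, stellarators and the geomagnetic field have no axial symmetry, and all three degrees of freedom remain. For such traps, the strongest result that we know is that of Benettin and Sempio \cite{BS}, who obtained confinement for exponentially long times. Normal forms displaying the three time scales near a minimum of the field strength were constructed in \cite{HKRV}. KAM theory is also used for the guiding centre approximation, see the discussion in \cite{BMN}, but in that model the magnetic moment is constant by construction. Finally, the abstract KAM theorems with several time scales \cite{Arnold,HLY} start from a normal form and assume that it is non-degenerate. To our knowledge, it has remained open whether a general trap without symmetry holds even a set of particles of positive measure forever.

We show that it holds nearly all the particles that have a drift shell. Their orbits lie on invariant three-tori, except for a set whose measure is smaller than every power of the gyroradius, and exponentially small if the field is analytic. The only hypothesis is the one under which the three adiabatic invariants are defined. The main observation is that the Lorentz equation supplies its own non-degeneracy. Multiplying the velocity by $\lambda$ multiplies the three adiabatic frequencies by $1$, $\lambda$ and $\lambda^2$, so the frequency vector moves along a curve contained in no plane through the origin. A second theorem covers the passing particles of a toroidal field with magnetic shear.

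The tools that we combine with this observation are classical. Exponentially accurate averaging is due to Neishtadt \cite{N84}, and so is its use to bound the measure of the complement of the tori, in two degrees of freedom \cite{N81}. Averaging first over the gyration and then over the bounce follows \cite{Gardner,BS}. The replacement of twist by the curvature of the frequency map comes from \cite{Pyartli,Russmann,Sevryuk}. Our KAM iteration is a version of Arnold's, with smoothing and extension in the manner of \cite{Poschel,CG}. We include the proofs because the dependence of the estimates on the gyroradius is essential.

Section \ref{sec:setting} fixes the notation. Section \ref{sec:results} defines trapped and passing particles and states the results. In Section \ref{sec:lemmas} we prove three lemmas on changes of variables, and in Section \ref{sec:nf} we use them to obtain normal forms. Section \ref{sec:proof} contains the iterative lemma, the convergence argument and the proofs of the results. The exponents of the iteration are collected in Appendix \ref{ap:exponents}.

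\section{Setting}\label{sec:setting}

\subsection{Basic notation}
We write $\TT=\RR/2\pi\ZZ$. Vectors in physical space carry the Euclidean norm, and Fourier indices carry the $\ell^1$ norm. Action-angle variables carry the maximum norm, and matrices the induced norm. We denote by $\norm{\cdot}_l$ the $C^l$ norm, by $\aver{\cdot}$ the average over the angles under consideration, and by $\Leb$ the Lebesgue measure. The letters $C,c$ stand for positive constants, independent of $\ep$, that may change from line to line. The parameter $\ep>0$ is always taken small enough.

\subsection{Symplectic setting}
A \emph{magnetic field} is a nowhere vanishing $C^\infty$ vector field $B=\operatorname{curl}A$ on an open set $U\subset\RR^3$. We set $b=|B|$ and $e_0=B/b$, and we write $\pd_s$ for the derivative along $e_0$. The Lorentz equation is
\begin{equation}\label{eq:lorentz}
\dot x=v,\qquad \dot v=\ep^{-1}\,v\times B(x).
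\end{equation}
Let $\beta(Y,Y')=B\cdot(Y\times Y')$ be the flux form, which is exact. With the convention $i_{X_H}\Omega=-dH$, equation \eqref{eq:lorentz} is Hamiltonian for
\[
H=\tfrac12|v|^2,\qquad \Omega_\ep=dv\wedge dx+\ep^{-1}\beta .
\]
The Liouville measure of $\Omega_\ep$ is $dx\,dv$.

\subsection{Analytic setting}\label{sec:analytic}
We treat two cases together. In the \emph{smooth case} we fix a large integer $N$ and put $\delta=\ep^N$. Constants and neighbourhoods may then depend on $N$. In the \emph{analytic case} $B$ is real-analytic and $\delta=e^{-c/\ep}$, for a small enough $c$.

A family of functions indexed by $\ep$ is \emph{regular} near a compact set if, on a neighbourhood independent of $\ep$, it is uniformly bounded in every $C^l$ norm. In the analytic case we require uniformly bounded holomorphic extensions to a fixed complex neighbourhood. The symbols $\cO(\ep^k)$ and $\cO(\delta)$ denote a regular family multiplied by $\ep^k$ and $\delta$. After shrinking the neighbourhood, regularity is preserved by differentiation and composition. Moreover, if an equation is changed by $\cO(\ep^k)$, with $k\geq1$, then a non-degenerate solution changes by $\cO(\ep^k)$. We shrink neighbourhoods finitely many times without comment.

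A family $g$ is \emph{moderate} if $\norm{g}_l\leq C_l\ep^{-p_l}$ for every $l$, with exponents $p_l$ that do not depend on $N$. Compositions of moderate maps are moderate.

We use the following consequence of the approximation lemma of Jackson, Moser and Zehnder \cite[Lemma 3]{Salamon}. There are convolution operators $\mathsf S_r$, for $0<r\leq1$, that take bounded continuous functions on $\RR^6$ to real entire functions, such that for $l\leq L$ and $r'\leq r$,
\begin{equation}\label{eq:smoothing}
\begin{gathered}
\sup_{|\im z|\leq r}|D^l\mathsf S_rg|\leq C\norm{g}_l,\qquad
\norm{\mathsf S_rg-g}_l\leq Cr^{L-l}\norm{g}_L,\\
\sup_{|\im z|\leq r'}|\mathsf S_rg-\mathsf S_{r'}g|\leq Cr^L\norm{g}_L .
\end{gathered}
\end{equation}
Here $C$ depends only on $L$. Being convolutions, these operators preserve periodicity in a variable and independence of a variable.

\section{Trapped and passing particles}\label{sec:results}

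\subsection{Drift shells and adiabatic tori}
Let $v_\perp$ be the component of $v$ orthogonal to $B(x)$. If $v_\perp\neq0$, the \emph{magnetic moment} and the \emph{mirror value} of $(x,v)$ are
\[
\mu=\frac{|v_\perp|^2}{2b(x)},\qquad m=\frac{|v|^2}{2\mu}.
\]
A \emph{bounce segment} with mirror value $m$ is a compact arc $\sigma$ of a field line such that $b<m$ in its interior, while $b=m$ and $\pd_sb\neq0$ at its two ends. Distinct segments with the same mirror value are disjoint. The segments form a three-dimensional manifold, on which $m$ and the intersection with a transversal to $B$ are local coordinates. The function
\[
j(\sigma)=\frac1\pi\int_\sigma\sqrt{2(m-b)}\,ds
\]
is smooth on this manifold, and analytic in the analytic case. To see this, write $m-b=(s-s_-)(s_+-s)q$ with $q>0$, where $s_\pm$ are the ends, and rescale $[s_-,s_+]$ to a fixed interval.

\begin{definition}
A drift shell is a compact connected component $\Gamma$ of a level set of $(m,j)$, along which $dm\wedge dj\neq0$. A point $(x,v)$ is trapped if $v_\perp\ne0$ and $x$ lies on a bounce segment $\sigma(x,v)$, with mirror value $m(x,v)$, that belongs to a drift shell. We denote by $\cT$ the set of trapped points.
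\end{definition}

Thus a drift shell is a circle of bounce segments, along which the averaged drift never stops. The set $\cT$ is open, and it is foliated by the \emph{adiabatic tori}
\[
\{(x,v):\ \mu(x,v)=\mu_0,\ \sigma(x,v)\in\Gamma\}.
\]
They are labelled locally by the three invariants of \cite{NT},
\[
\mu,\qquad J=\sqrt{\mu}\,j,\qquad \Phi=\frac1{2\pi}\oint A\cdot dx .
\]
The last integral is taken along the midpoints of the segments of $\Gamma$, with nearby shells oriented coherently.

\subsection{Flux surfaces}
We say that an open set $V\subset U$ has \emph{sheared flux surfaces} if it carries smooth coordinates $(\psi,\vt,\vp)$, with $\psi$ in an interval and $(\vt,\vp)\in\TT^2$, such that
\[
\beta=d\psi\wedge\big(d\vt-\iota(\psi)\,d\vp\big),\qquad \iota'(\psi)\neq0 .
\]
Nothing is assumed about the shape of these surfaces or about $b$. A point $(x,v)$ with $x\in V$ and $v_\perp\neq0$ is \emph{passing} if $m(x,v)$ exceeds the maximum of $b$ on the surface $\psi=\psi(x)$. We denote by $\cP$ the set of passing points with $|v|=1$.

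\subsection{The KAM theorems}

\begin{theorem}[KAM theorem for trapped particles]\label{thm:trapped}
Let $B$ be a magnetic field and let $K\subset\cT$ be compact. For every $N$ there are $C,\ep_0>0$ such that, for each $0<\ep<\ep_0$, the following holds for all initial conditions in $K$ outside a set of measure at most $C\ep^N$.
\begin{itemize}
\item[$i)$] The solution of \eqref{eq:lorentz} lies on a $C^1$ invariant three-torus, on which the flow is conjugate to a Diophantine linear flow.
\item[$ii)$] For all $t\in\RR$, the solution stays within distance $C\ep$ of the adiabatic torus through its initial condition. In particular, $\mu$, $J$ and $\Phi$ never change by more than $C\ep$.
\end{itemize}
If $B$ is real-analytic, the bound $C\ep^N$ can be replaced by $e^{-c/\ep}$ for some $c>0$.
\end{theorem}

\begin{theorem}[KAM theorem for passing particles]\label{thm:passing}
Suppose that $V$ has sheared flux surfaces. Let $K\subset\cP$ be compact and let $0<a<1/2$. There are $C,\ep_0>0$ such that, for each $0<\ep<\ep_0$, all points of $K$ outside a set of five-dimensional volume at most $C\ep^a$ lie on $C^1$ invariant three-tori of \eqref{eq:lorentz}. On each torus, $\psi$ varies by at most $C\ep^{1-a}$ and $\mu$ by at most $C\ep$.
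\end{theorem}

In the two standard examples of traps, $\cT$ contains almost every particle outside the loss cone.

\begin{corollary}[Magnetic wells]\label{cor:well}
Let $B$ be real-analytic, and let $\cW$ be a compact connected component of $\{b\leq b_1\}$. Assume that $\pd_s^2b>0$ at the points of $\cW$ where $\pd_sb=0$. Let
\[
\cC=\{(x,v):\ x\in\cW,\ |v|\leq1,\ v_\perp\neq0,\ m(x,v)<b_1\}.
\]
Then almost every point of $\cC$ is trapped. The measure of the points of $\cC$ whose trajectory ever leaves $\cW$ tends to zero with $\ep$.
\end{corollary}

The hypothesis holds in a small enough well around any non-degenerate minimum of $b$. An example is the minimum at the origin for $B=(x_2,x_3,1+x_1^2)$.

\begin{corollary}[Radiation belts]\label{cor:dipole}
For the dipole $B_0=\nabla(x_3/|x|^3)$ the trapped set has full measure. Let $K$ be a compact subset of it. Then Theorem \ref{thm:trapped} applies to $K$ for every magnetic field that is sufficiently $C^3$-close to $B_0$ on a large compact subset of $\RR^3\setminus\{0\}$. The perturbation need not be symmetric, and its admissible size is independent of $\ep$.
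\end{corollary}

\begin{remark}
After rescaling time, \eqref{eq:lorentz} describes particles of speed $\ep|v|$ in the fixed field $B$. Hence the theorems also concern slow particles in a given field. In Theorem \ref{thm:trapped} the speed is one of the variables over which the measure is taken. By Fubini's theorem the conclusion holds on most energy levels, but we make no claim about a prescribed level.
\end{remark}

\begin{remark}
Suppose that $V$ has sheared flux surfaces, and that almost every particle over $V$ either is passing or has a drift shell contained in $V$. This is what omnigenous designs aim at \cite{HM,BMN}. Then the two theorems show that the measure of the points of a compact subset of $V\times\RR^3$ whose trajectory ever leaves $V$ tends to zero with $\ep$.
\end{remark}

\begin{remark}
Three-tori do not separate a five-dimensional energy level, so the theorems do not confine the exceptional particles. Nor do they cover particles whose drift takes them from one class of bounce motion to another, since these have no drift shell.
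\end{remark}

\section{Adapted coordinates and averaging}\label{sec:lemmas}

\subsection{Guiding centre coordinates}
The following lemma is an instance of the Darboux--Weinstein theorem \cite{Weinstein}. Coordinates of this kind are used near a point in \cite{HKRV}.

\begin{lemma}\label{lem:gc}
Let $V\subset U$ be open. Suppose that $V$ carries a closed one-form $\eta$ with $\nu:=\eta(e_0)\neq0$, and a unit vector field $e_1$ orthogonal to $B$, both analytic in the analytic case. Put $e_2=e_0\times e_1$. Near any compact subset of $V\times\RR\times(0,\infty)\times\TT$ there are embeddings $\Lambda_\ep=\Lambda_0+\cO(\ep)$ into phase space such that
\begin{gather*}
\Lambda_0(X,u,\mu,\te_1)=\Big(X,\ \nu u\,e_0+\sqrt{2\mu b}\,(e_1\sin\te_1+e_2\cos\te_1)\Big),\\
\Lambda_\ep^*\Omega_\ep=\ep\,d\mu\wedge d\te_1+du\wedge\eta+\ep^{-1}\beta .
\end{gather*}
In particular, $H\circ\Lambda_\ep=\frac12\nu^2u^2+\mu b+\cO(\ep)$.
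\end{lemma}

\begin{proof}
In the variable $p=\ep v$, the form $\ep\Omega_\ep$ becomes $\Omega=dp\wedge dx+\beta$. For $X\in V$ and $w=(u,\xi_1,\xi_2)\in\RR^3$, set
\[
p_\perp=\sqrt b\,(\xi_2e_1+\xi_1e_2),\qquad p=\nu u\,e_0+p_\perp .
\]
Let $\eta^\sharp$ be the vector dual to $\eta$. Since $u\eta^\sharp-p$ is orthogonal to $B$, there is a unique $\rho$ orthogonal to $B$ with $B\times\rho=u\eta^\sharp-p$. Define $F(X,w)=(X+\rho,p)$.

At $w=0$, the differential of $F$ sends $(Y,0)$ to $(Y,0)$ and $(0,w)$ to $(\rho,p)$. We have
\[
\Omega\big((Y,0),(Y',0)\big)=\beta(Y,Y'),\qquad
\Omega\big((\rho,p),(Y,0)\big)=(p+B\times\rho)\cdot Y=u\,\eta(Y).
\]
If $u=0$, then $\rho=B\times p_\perp/b^2$, and for any $w'$,
\[
\Omega\big((\rho,p),(\rho',p')\big)=-p'\cdot\rho=\xi_1\xi_2'-\xi_2\xi_1' .
\]
Hence $F^*\Omega$ agrees at the points of $\{w=0\}$ with the symplectic form $\Omega'=\beta+du\wedge\eta+d\xi_1\wedge d\xi_2$.

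The radial homotopy in $w$ gives $F^*\Omega-\Omega'=d\tau$, with $\tau$ vanishing to second order at $w=0$. The vector field defined by $i_{Y_t}(\Omega'+t\,d\tau)=-\tau$ also vanishes to second order. Its time-one map $G$ therefore satisfies $G=\id+O(|w|^2)$ and $(F\circ G)^*\Omega=\Omega'$. All these objects are independent of $\ep$, and they are analytic in the analytic case.

Now define $\Lambda_\ep$ by $(x,\ep v)=F\circ G(X,\ep w)$, with $(\xi_1,\xi_2)=\sqrt{2\mu}\,(\cos\te_1,\sin\te_1)$. The second component of $F\circ G$ vanishes at $w=0$, so $\Lambda_\ep$ extends smoothly, or analytically, to $\ep=0$, with the stated value. The formula for $\Lambda_\ep^*\Omega_\ep$ follows by scaling $\Omega'$. Since $\Lambda_0$ is an embedding, so is $\Lambda_\ep$ near a compact set.
\end{proof}

\subsection{Averaging over one fast angle}
Consider variables $(I,\te,z)$, with $I\in\RR$ and $\te\in\TT$, in which Hamiltonian vector fields act by
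\begin{equation}\label{eq:bracket}
X_\chi g=\chi_Ig_\te-\chi_\te g_I+\ep\,\Pi(d_z\chi,d_zg),
\end{equation}
with $\Pi$ regular. Some components of $z$ may be parameters.

This applies to $\ep^{-1}\Lambda_\ep^*\Omega_\ep$, with $(I,\te)=(\mu,\te_1)$. Indeed, in local coordinates with $\eta=dz_1$ and $\beta=dz_2\wedge dz_3$, we have $\Pi=\pd_u\wedge\pd_{z_1}+\ep\,\pd_{z_2}\wedge\pd_{z_3}$.

\begin{lemma}[Neishtadt]\label{lem:aver}
Let $H=h(I,z)+\cO(\ep)$ near $Z\times\TT$, where $Z$ is a compact set of values of $(I,z)$, $h$ is independent of $\ep$, and $\pd_Ih\neq0$ on $Z$. There is a composition of Hamiltonian flows $G=\id+\cO(\ep)$ such that
\[
H\circ G=\bar H(I,z)+\cO(\delta),\qquad \bar H=h+\cO(\ep).
\]
\end{lemma}

\begin{proof}
Start from $h_1=h$ and $f_1=H-h$. Given $h_n(I,z)+f_n$, let
\[
\chi=(\pd_Ih_n)^{-1}\int_0^\te\big(f_n-\aver{f_n}\big)\,d\te',
\]
and let $\phi^t$ be the flow of $X_\chi$. Taylor's formula gives $(h_n+f_n)\circ\phi^1=h_{n+1}+f_{n+1}$, where $h_{n+1}=h_n+\aver{f_n}$ and
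\[
f_{n+1}=\ep\,\Pi(d_z\chi,d_zh_n)+\int_0^1\Big(X_\chi\big(f_n+(1-t)X_\chi h_n\big)\Big)\circ\phi^t\,dt .
\]
By induction $f_n=\cO(\ep^n)$, which settles the smooth case.

In the analytic case, suppose that $|f_n|\leq a_n$, $|dh_n|\leq C$ and $|\pd_Ih_n|\geq c$ on a complex neighbourhood. Then $|\chi|\leq Ca_n$. Reduce the width of the neighbourhood by $d\geq\ep$, and suppose that $a_n/d^2$ is small. By Cauchy's estimates, on the smaller neighbourhood,
\[
|\phi^1-\id|+|dh_{n+1}-dh_n|\leq\frac{Ca_n}{d},\qquad
|f_{n+1}|\leq C\Big(\frac\ep d+\frac{a_n}{d^2}\Big)a_n .
\]
One step with fixed $d$ gives $a_2=C\ep^2$. From then on take $d=M\ep$, with $M$ a constant so large that we may take $a_{n+1}=a_n/2$. The sum of the quantities $a_n/d$ is at most $C\ep$. Hence the bounds on $h_n$ persist, and the composition is $\id+\cO(\ep)$. We can make $\lfloor c/\ep\rfloor$ steps while losing at most half of the width, and the remainder is then $\cO(\delta)$.
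\end{proof}

\subsection{Correction of the faster angles}
Once an angle has been averaged out, its action becomes a parameter for the remaining variables. A change of those variables that depends on the parameter must be compensated by a shift of the angle.

\begin{lemma}\label{lem:lift}
Let $F(I,z)$ be a regular map, with $I$ in a ball of $\RR^k$ and $z$ in the product of a ball and a torus. Let $\lambda$ and $\lambda'$ be one-forms on the target and on the space of $z$, with $\ep\lambda$ and $\ep\lambda'$ regular. Suppose that $F(I,\cdot)^*\lambda-\lambda'$ is exact for each $I$. Given $c_1,\dots,c_k\in\{\ep,1\}$, there is a moderate function $g(I,z)\in\RR^k$ such that
\[
\hat F(I,\te,z)=\big(I,\ \te+g(I,z),\ F(I,z)\big)
\]
pulls $\sum c_i\,dI_i\wedge d\te_i+d\lambda$ back to $\sum c_i\,dI_i\wedge d\te_i+d\lambda'$.
\end{lemma}

\begin{proof}
Let $S(I,\cdot)$ be the primitive of $F(I,\cdot)^*\lambda-\lambda'$ that vanishes at a fixed point. Then $\ep S$ is regular. As forms in $(I,z)$, we have $F^*\lambda=\lambda'+dS+\sum q_i\,dI_i$, with $\ep q_i$ regular. Thus $F^*d\lambda=d\lambda'-\sum dI_i\wedge dq_i$, and it suffices to take $g_i=q_i/c_i$.
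\end{proof}

\section{Normal forms}\label{sec:nf}

\subsection{The normal form for trapped particles}
Fix an adiabatic torus $T_0$, with drift shell $\Gamma_0$ and mirror value $m_0$. Write $I=(\mu,J,\Phi)$, and let $I^0=(\mu_0,J_0,\Phi_0)$ be its value on $T_0$. For $I$ near $I^0$, let $T(I)$ be the nearby adiabatic torus with invariants $I$, and let $\cE(I)$ be the value of $H$ on it.

\begin{proposition}\label{prop:nf}
There are a ball $D$ centred at $I^0$ and embeddings $\cN_\ep:D\times\TT^3\to U\times\RR^3$ with the following properties.
\begin{itemize}
\item[$i)$] $\cN_\ep^*\Omega_\ep=\ep\,dI_1\wedge d\te_1+dI_2\wedge d\te_2+\ep^{-1}dI_3\wedge d\te_3$. In particular, $\cN_\ep$ preserves Lebesgue measure.
\item[$ii)$] $H\circ\cN_\ep=h_\ep(I)+f_\ep(I,\te)$, where $h_\ep=\cE+\cO(\ep)$, the function $f_\ep$ is moderate, and $\norm{f_\ep}_0\leq C\delta$.
\item[$iii)$] There are embeddings $\tilde\cN_\ep=\tilde\cN_0+\cO(\ep)$ such that, for all $I\in D$,
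\[
\cN_\ep(\{I\}\times\TT^3)=\tilde\cN_\ep(\{I\}\times\TT^3),\qquad \tilde\cN_0(\{I\}\times\TT^3)=T(I).
\]
\item[$iv)$] None of the three partial derivatives of $\cE$ vanishes on $D$.
\end{itemize}
\end{proposition}

\begin{proof}
\emph{Coordinates near the shell.} The midpoints of the segments near $\Gamma_0$ with mirror value $m_0$ form a surface transverse to $B$. On it, $\beta$ is an area form and $j$ has a compact regular level curve. Let $(\psi,\alpha)\in\RR\times\TT$ be action-angle variables for $j$ near this curve. Extend them as constants along field lines, and let $s$ be the arc length from the surface.

The segments of $\Gamma_0$ are disjoint, so $(\psi,\alpha,s)$ are coordinates near their union. Since $i_B\beta=0$ and $d\beta=0$, we have $\beta=d\psi\wedge d\alpha$ there. The shell is given by $\psi=\psi_0$, $m=m_0$, and $\pd_\psi j\neq0$ along it. We orient the shells by $\alpha$ and add a constant to $\psi$ so that $2\pi\Phi=\oint\psi\,d\alpha$.

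\smallskip
\emph{Gyration.} Apply Lemma \ref{lem:gc} with $\eta=ds$ and $e_1=\nabla\psi/|\nabla\psi|$, so that $\nu=1$. Then apply Lemma \ref{lem:aver} to the pair $(\mu,\te_1)$, which is possible because $b>0$. We obtain $G=\id+\cO(\ep)$ with
\[
H\circ\Lambda_\ep\circ G=H_1+\cO(\delta),\qquad H_1=\tfrac12u^2+\mu b+\cO(\ep),
\]
where $H_1$ does not depend on $\te_1$. The symplectic form is $\ep\,d\mu\wedge d\te_1+d\lambda$, with $\lambda=u\,ds+\ep^{-1}\psi\,d\alpha$.

\smallskip
\emph{Bounce.} Freeze $(\mu,\psi,\alpha)$. For $E$ near $\mu_0m_0$, the curve $\frac12u^2+\mu b=E$ is closed and regular. It encloses the area $2\pi J$, where
\[
J=\frac1\pi\int\sqrt{2(E-\mu b)}\,ds=\sqrt\mu\,j .
\]
We have $\pd_EJ>0$, $\pd_\mu J<0$ and $\pd_\psi J\neq0$. Solving for $E$ gives a function $E_0(\mu,J,\psi,\alpha)$ with
\begin{equation}\label{eq:signs}
\pd_\mu E_0>0,\qquad \pd_JE_0>0,\qquad \pd_\psi E_0\neq0 .
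\end{equation}
Let $\te_2$ be the angle conjugate to $J$, measured from the point with $s=0$ and $u>0$. For frozen $(\mu,\psi,\alpha)$, the form $u\,ds-J\,d\te_2$ is closed and has zero period, so it is exact. If only $\mu$ is frozen, it follows that
\[
\lambda=\lambda'+\tau+dS,\qquad \lambda'=J\,d\te_2+\ep^{-1}\psi\,d\alpha,\qquad \tau=\tau_1\,d\psi+\tau_2\,d\alpha,
\]
where $S,\tau_1,\tau_2$ are functions of $(\mu,J,\te_2,\psi,\alpha)$ independent of $\ep$.

To remove $\tau$, solve $i_{Y_t}(d\lambda'+t\,d\tau)=-\tau$ for $0\leq t\leq1$. Multiply the $d\psi$ and $d\alpha$ components of this linear system by $\ep$. The right-hand side becomes $\cO(\ep)$. At $\ep=0$ the matrix is block triangular and invertible, because $d\tau$ has no term in $dJ\wedge d\te_2$. Hence $Y_t=\cO(\ep)$. By Cartan's formula, the time-one map of $Y_t$ pulls $\lambda'+\tau$ back to $\lambda'$ plus an exact form.

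In the resulting variables $H_1=E_0+\cO(\ep)$. Apply Lemma \ref{lem:aver} to the pair $(J,\te_2)$, with $\mu$ as a parameter. Altogether we obtain a regular map $F_2$, from $(J,\te_2,\psi,\alpha)$ to $(u,s,\psi,\alpha)$ and depending on $\mu$, which differs by $\cO(\ep)$ from the frozen action-angle map. For each $\mu$ the form $F_2^*\lambda-\lambda'$ is exact, and
\[
H_1\circ F_2=H_2(\mu,J,\psi,\alpha)+\cO(\delta),\qquad H_2=E_0+\cO(\ep).
\]
Let $\hat F_2$ be the map given by Lemma \ref{lem:lift}, with $c_1=\ep$. It shifts $\te_1$, on which $H_1$ does not depend.

\smallskip
\emph{Drift.} We have $E_0(\mu_0,J_0,\psi_0,\alpha)=\mu_0m_0$ for all $\alpha$. By \eqref{eq:signs}, the equation $H_2=E$ can be solved as $\psi=\psi_*(E,\mu,J,\alpha)$, with $\pd_E\psi_*\neq0$. Define $h_\ep$ and $\te_3$ by
\[
I_3=\frac1{2\pi}\int_0^{2\pi}\psi_*\big(h_\ep(I),I_1,I_2,\alpha\big)\,d\alpha,\qquad
\te_3=\frac{\pd}{\pd I_3}\int_0^\alpha\psi_*\big(h_\ep(I),I_1,I_2,\alpha'\big)\,d\alpha' .
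\]
This is the usual action-angle map $F_3:(I_3,\te_3)\mapsto(\psi,\alpha)$, with parameters $(I_1,I_2)=(\mu,J)$. For fixed parameters, $\psi\,d\alpha-I_3\,d\te_3$ is exact. The map $F_3$ and the function $h_\ep$ differ by $\cO(\ep)$ from those obtained with $E_0$ in place of $H_2$, and the function obtained with $E_0$ is $\cE$. Let $\hat F_3$ be the map given by Lemma \ref{lem:lift}, with $(c_1,c_2)=(\ep,1)$ and the forms $\ep^{-1}\psi\,d\alpha$ and $\ep^{-1}I_3\,d\te_3$. It shifts $\te_1$ and $\te_2$, on which $H_2$ does not depend.

\smallskip
\emph{Conclusion.} Set $\cN_\ep=\Lambda_\ep\circ G\circ\hat F_2\circ\hat F_3$. Property $i)$ holds by construction. The function $f_\ep$ is a sum of two terms $\cO(\delta)$ composed with moderate maps, which gives $ii)$.

Let $\tilde\cN_\ep$ be the same composition with the shifts omitted. Then $\tilde\cN_\ep=\tilde\cN_0+\cO(\ep)$, and $\tilde\cN_0$ is an embedding that parameterizes the adiabatic tori. Moreover,
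\[
\cN_\ep(I,\te)=\tilde\cN_\ep\big(I,\ \te_1+g_1(I,\te_2,\te_3),\ \te_2+g_2(I,\te_3),\ \te_3\big)
\]
for some functions $g_1,g_2$. The inner map is a diffeomorphism of each torus $\{I\}\times\TT^3$. This proves $iii)$, and shows that $\cN_\ep$ is an embedding.

Finally, differentiate the definition of $\cE$. With $q=1/\pd_\psi E_0$, and averages in $\alpha$ along the level curve,
\[
\nabla\cE=\frac1{\aver{q}}\big(\aver{q\,\pd_\mu E_0},\ \aver{q\,\pd_JE_0},\ 1\big).
\]
Since $q$ has constant sign, $iv)$ follows from \eqref{eq:signs}.
\end{proof}

\subsection{Automatic non-degeneracy of the frequencies}
We know nothing about the determinant of the Hessian of $\cE$. The next lemma takes the place of a twist condition.

\begin{lemma}\label{lem:nondeg}
For every ball $D_2\subset D$ centred at $I^0$, there are a smaller concentric ball $D_1$ and a constant $C$ with the following property. If $\norm{h-\cE}_{C^4(D_2)}\leq1/C$, then for all $\ell\in\RR^3\setminus\{0\}$ and $\kappa>0$,
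\[
\Leb\big\{I\in D_1:\ |\ell\cdot\nabla h(I)|<\kappa|\ell|\big\}\leq C\sqrt\kappa .
\]
\end{lemma}

\begin{proof}
The map $v\mapsto e^tv$ does not change $m(x,v)$. Hence it changes neither the bounce segment nor the drift shell. It multiplies $H$ and $\mu$ by $e^{2t}$, and $J$ by $e^t$. Therefore
\[
\cE(I^t)=e^{2t}\cE(I),\qquad I^t:=(e^{2t}I_1,\ e^tI_2,\ I_3).
\]
Differentiating in $I$, and writing $\omega=\nabla\cE(I)$, we find
\begin{equation}\label{eq:moment}
\ell\cdot\nabla\cE(I^t)=\ell_1\omega_1+\ell_2\omega_2\,e^t+\ell_3\omega_3\,e^{2t}.
\end{equation}
The Wronskian of $1,e^t,e^{2t}$ does not vanish, and neither does any $\omega_i$.

Choose a closed flow box $\{I^t:\ I\in\Sigma,\ |t|\leq t_0\}\subset D_2$, where $\Sigma$ is a small disc around the centre of $D_2$ in the plane $I_1=\mu_0$. Take $D_1$ inside this box. Let $|\ell|=1$ and $g(t)=\ell\cdot\nabla h(I^t)$. By \eqref{eq:moment} and compactness, if $h$ is close enough to $\cE$, then
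\[
\norm{g}_3\leq C,\qquad \max\{|g(t)|,|g'(t)|,|g''(t)|\}\geq c,
\]
uniformly in $\ell$, in $I\in\Sigma$ and in $|t|\leq t_0$.

We can thus divide $[-t_0,t_0]$ into a bounded number of intervals, on each of which one of $|g|,|g'|,|g''|$ is at least $c/2$. We may assume $\kappa<c/2$. On such an interval the set $\{|g|<\kappa\}$ is, respectively, empty, of length at most $C\kappa$, or of length at most $C\sqrt\kappa$. Integration over $\Sigma$ ends the proof.
\end{proof}

\subsection{The normal form for passing particles}
Here we work in the smooth case, with $V$ and $a$ as in Theorem \ref{thm:passing}. Let $P$ be a primitive of $\iota$. For families of functions of $(\mu,\bpsi)$ and some angles, we write $g\in\cS^q$ if each partial derivative of $g$ is bounded by $C\ep^{q-al}$, where $l$ is the number of differentiations in $\bpsi$. The constant may depend on the derivative. Note that $\cS^q\cS^{q'}\subset\cS^{q+q'}$.

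\begin{proposition}\label{prop:pass}
Let $(x_0,v_0)\in\cP$, $\mu_0=\mu(x_0,v_0)$ and $\psi_0=\psi(x_0)$. There are a rectangle $D$ centred at $(\mu_0,\psi_0)$, coordinates $(\mu,\bpsi,\te)\in D\times\TT^3$ on a part of $\{|v|=1\}$, and a closed set $\cD$ of values of $\bpsi$, with the following properties.
\begin{itemize}
\item[$i)$] The coordinates $\mu$ and $\bpsi$ differ from $\mu(x,v)$ and $\psi(x)$ by at most $C\ep$ and $C\ep^{1-a}$. The volume of $\{|v|=1\}$ has density at most $C$ in these coordinates. For each smaller concentric rectangle $D'$, the set $D'\times\TT^3$ covers a neighbourhood of $(x_0,v_0)$ independent of $\ep$.
\item[$ii)$] With $\te_3$ as time, the orbits are those of the Hamiltonian $P(\bpsi)-\ep Q(\mu,\bpsi)+f$, for the form $\ep^2d\mu\wedge d\te_1+d\bpsi\wedge d\te_2$.
\item[$iii)$] The function $f$ is moderate, and $|f|\leq C\ep^N$ where $\dist(\bpsi,\cD)\leq\ep$. The complement of $\cD$ has measure at most $C\ep^a$.
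\item[$iv)$] $Q\in Q_0+\cS^{1-2a}$, where $Q_0$ is independent of $\ep$ and $\pd_\mu^2Q_0\neq0$.
\end{itemize}
\end{proposition}

\begin{proof}
The field $B$ is parallel to $\pd_\vp+\iota\pd_\vt$, so Lemma \ref{lem:gc} applies with $\eta=d\vp$ and $e_1=\nabla\psi/|\nabla\psi|$. Average over the gyration angle, which we now call $\zeta$, by Lemma \ref{lem:aver}. Then solve $H=1/2$ for $u$, on the branch that corresponds to $v_0$:
\[
u=W(\mu,\psi,\vt,\vp)+\cO(\ep^N),\qquad W=W_0+\cO(\ep),\qquad W_0=\pm\nu^{-1}\sqrt{1-2\mu b}.
\]
The radicand is positive because the particle is passing. The variables $(\mu,\zeta,\psi,\vt,\vp)$ are coordinates on the energy level, and they differ by $\cO(\ep)$ from coordinates independent of $\ep$. The orbits are the characteristics of
\begin{equation}\label{eq:cartan}
\ep\Omega_\ep=d\big(\ep^2\mu\,d\zeta+\psi\,d\vt-(P(\psi)-\ep u)\,d\vp\big).
\end{equation}

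Given $S(\mu,\bpsi,\vt,\vp)\in\cS^{-a}$, define new variables by
\[
\psi=\bpsi+\ep S_\vt,\qquad \te_1=\zeta+\ep^{-1}S_\mu,\qquad \te_2=\vt+\ep S_{\bpsi},\qquad \te_3=\vp .
\]
Since $\ep S_{\vt\bpsi}\in\cS^{1-2a}$ tends to zero, this is a change of coordinates, moderate together with its inverse. It preserves volume, and $i)$ follows. It also preserves the shape of \eqref{eq:cartan}, with $P(\psi)-\ep u$ replaced by $P(\psi)-\ep u+\ep S_\vp$. Up to a moderate term bounded by $C\ep^N$, the new Hamiltonian is
\[
P(\bpsi)+\ep\big(\cL S-\cF(S)\big),
\]
where $\cL=\pd_\vp+\iota(\bpsi)\pd_\vt$ and
\[
\cF(S)=W(\mu,\bpsi+\ep S_\vt,\vt,\vp)-\ep S_\vt^2\int_0^1(1-t)\,\iota'(\bpsi+t\ep S_\vt)\,dt .
\]
For $S,S'\in\cS^{-a}$, the chain rule and the mean value formula give
\begin{equation}\label{eq:F}
\cF(S)\in W_0+\cS^{1-2a},\qquad S-S'\in\cS^q\ \Longrightarrow\ \cF(S)-\cF(S')\in\cS^{q+1-a}.
\end{equation}

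We next construct an approximate inverse of $\cL$. For $k\in\ZZ^2\setminus\{0\}$, let $d_k=k_1\iota(\bpsi)+k_2$. Let $\kappa$ be smooth, equal to $0$ on $[-\frac12,\frac12]$ and to $1$ outside $[-1,1]$. Put
\[
\cR g=\sum_{k\neq0}\frac{\kappa(\ep^{-a}|k|^3d_k)}{i\,d_k}\,\hat g_k\,e^{i(k_1\vt+k_2\vp)}.
\]
The $l$-th derivative of the multiplier is bounded by $C|k|^{3+4l}\ep^{-a(1+l)}$. The decay of the Fourier coefficients absorbs the powers of $|k|$, so $\cR\cS^q\subset\cS^{q-a}$.

Let $\cD$ be the set where $|d_k|\geq2\ep^a|k|^{-3}$ for all $k\neq0$. Since $\iota'\neq0$, its complement has measure at most $C\ep^a\sum|k|^{-3}\leq C\ep^a$. If $\dist(\bpsi,\cD)\leq\ep$ and $|k|\leq\ep^{-1/10}$, the cutoff equals $1$. For these values of $\bpsi$, and for $g\in\cS^0$, the difference $\cL\cR g-(g-\aver g)$ is therefore smaller than every power of $\ep$.

Define $S_0=0$ and $S_{n+1}=\cR\cF(S_n)$. By \eqref{eq:F}, $S_n\in\cS^{-a}$ and $S_{n+1}-S_n\in\cS^{-a+n(1-2a)}$. Fix $n$ with $n(1-2a)\geq N$, and take $S=S_{n+1}$ and $Q=\aver{\cF(S_n)}$. Then $|\cL S-\cF(S)+Q|\leq C\ep^N$ where $\dist(\bpsi,\cD)\leq\ep$. This proves $ii)$ and $iii)$. Property $iv)$ holds with $Q_0=\aver{W_0}$, because $\pd_\mu^2W_0=\mp\nu^{-1}b^2(1-2\mu b)^{-3/2}$ has constant sign.
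\end{proof}

\section{Proof of the KAM theorems}\label{sec:proof}

The remainders in Section \ref{sec:nf} are very small, but the other bounds deteriorate like powers of $\ep$. We therefore need a persistence result whose threshold is polynomial in all the data, and which assumes nothing about the frequency map. We make no attempt to optimize the exponents.

\begin{proposition}\label{prop:kam}
There is an absolute constant $\ga_0>0$ with the following property. Let $0<\ga<\ga_0$, and let $H=h(y)+f(y,\te)$ be a Hamiltonian on $(\RR^3\times\TT^3,dy\wedge d\te)$ with
\[
\norm{h}_{302}+\norm{f}_{302}\leq\ga^{-1},\qquad \norm{f}_0\leq\ga^{201}.
\]
Then there are $h_*\in C^4(\RR^3)$ and a $C^1$ symplectic diffeomorphism $\Psi$ of $\RR^3\times\TT^3$, with $\norm{h_*-h}_4\leq\ga$ and $\norm{\Psi-\id}_1\leq\ga$, such that whenever
\begin{equation}\label{eq:dioph}
|k\cdot\nabla h_*(y)|\geq\ga|k|^{-7}\qquad\text{for all }k\in\ZZ^3\setminus\{0\},
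\end{equation}
the curves $t\mapsto\Psi\big(y,\te+t\nabla h_*(y)\big)$ are orbits of $H$.
\end{proposition}

\subsection{The iterative lemma}
In this subsection and the next, the constants $C$ are absolute. Let
\[
r_n=\ga^{(3/2)^n},\qquad H_n=\mathsf S_{2r_n}H .
\]
For $\cG\subset\RR^3$, define the complex domains
\[
\cU(\cG,r,t)=\{(y,\te):\ \dist(y,\cG)<t\,r^{20},\ |\im\te|<t\,r\}.
\]
The data at step $n$ are a closed set $\cG_n\subset\RR^3$, a smooth function $h_n$ on $\RR^3$, and a smooth symplectic diffeomorphism $\Psi_n$ of $\RR^3\times\TT^3$. We call them \emph{admissible} if the restrictions of $h_n$ and $\Psi_n$ to the real part of $\cU_n:=\cU(\cG_n,r_n,1)$ extend holomorphically to $\cU_n$, and satisfy there
\begin{equation}\label{eq:admissible}
|D^2h_n|\leq\ga^{-2}-r_n,\qquad |D\Psi_n|\leq2-r_n,\qquad |f_n|\leq r_n^{200},
\end{equation}
where $f_n:=H_n\circ\Psi_n-h_n$.

\begin{lemma}[The iterative lemma]\label{lem:iter}
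Suppose that the data at step $n$ are admissible, and let $r=r_n$. If $\ga_0$ is small enough, there are admissible data at step $n+1$ with
\begin{gather*}
\cG_{n+1}=\big\{y\in\cG_n:\ |k\cdot\nabla h_n(y)|\geq\tfrac12r^{15}\ \text{ for }0<|k|\leq r^{-2}\big\},\\
\norm{h_{n+1}-h_n}_4\leq Cr^{120},\qquad \Psi_{n+1}=\Psi_n\circ\phi_n,\qquad \norm{\phi_n-\id}_2\leq Cr^{118}.
\end{gather*}
\end{lemma}

\begin{proof}
Write $\cU(t)=\cU(\cG_{n+1},r,t)$, so that $\cU_{n+1}\subset\cU(1/4)$. We have $|D^2h_n|\leq r^{-2}$, because $r\leq\ga$. Hence, on $\cU(1)$ and for $0<|k|\leq r^{-2}$,
\[
|k\cdot\nabla h_n|\geq\tfrac12r^{15}-Cr^{-2}r^{-2}r^{20}\geq r^{16}.
\]
Let $\hat f_k(y)$ be the Fourier coefficients of $f_n$, which satisfy $|\hat f_k|\leq r^{200}e^{-|k|r}$. Put
\[
\tilde f=\sum_{0<|k|\leq r^{-2}}\hat f_k\,e^{ik\cdot\te},\qquad
\chi=\sum_{0<|k|\leq r^{-2}}\frac{\hat f_k}{ik\cdot\nabla h_n}\,e^{ik\cdot\te},
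\]
so that $X_\chi h_n=-\tilde f$. Each sum has at most $Cr^{-6}$ terms. Thus $|\tilde f|\leq Cr^{194}$ and $|\chi|\leq Cr^{178}$ on $\cU(1)$. On $\cU(3/4)$, each derivative costs a factor of at most $Cr^{-20}$.

Choose a smooth function $\kappa$ on $\RR^3$, equal to $1$ where $\dist(y,\cG_{n+1})\leq r^{20}/2$ and supported where this distance is less than $3r^{20}/4$, with $\norm{\kappa}_l\leq Cr^{-20l}$ for $l\leq4$. Let $h_{n+1}=h_n+\kappa\hat f_0$, and let $\phi_n$ be the time-one map of the Hamiltonian $\kappa\chi$. We have
\[
\norm{\kappa\hat f_0}_4\leq Cr^{120},\qquad \norm{\kappa\chi}_3\leq Cr^{118},
\]
and this gives the two estimates in the statement.

For $0\leq t\leq1$, the holomorphic flow $\phi^t$ of $\chi$ maps $\cU(1/4)$ into $\cU(1/2)$, and satisfies $|D\phi^t|\leq1+Cr^{118}$. At real points of $\cU(1/4)$ we have $\phi^1=\phi_n$. Hence $h_{n+1}$ and $\Psi_{n+1}$ extend to $\cU(1/4)$. The first two bounds in \eqref{eq:admissible} persist, because $Cr^{118}\leq r_n-r_{n+1}$.

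By Taylor's formula, on $\cU_{n+1}$,
\[
f_{n+1}=\sum_{|k|>r^{-2}}\hat f_k\,e^{ik\cdot\te}
+\int_0^1\Big(X_\chi\big(f_n-(1-t)\tilde f\big)\Big)\circ\phi^t\,dt
+(H_{n+1}-H_n)\circ\Psi_{n+1}.
\]
The first term is bounded by $\sum_{|k|>r^{-2}}e^{-3|k|r/4}\leq r^{301}$. The second is bounded by $Cr^{158}r^{174}=Cr^{332}$.

For the third, note that $\cU_{n+1}$ contains the segment joining each of its points to its real part. Since $\Psi_{n+1}$ is real and $|D\Psi_{n+1}|\leq2$, we get $|\im\Psi_{n+1}|\leq2r_{n+1}$ on $\cU_{n+1}$. By \eqref{eq:smoothing}, the third term is at most $Cr^{302}\ga^{-1}\leq Cr^{301}$. Altogether, $|f_{n+1}|\leq r^{300}=r_{n+1}^{200}$.
\end{proof}

\subsection{Convergence of the iterative procedure}

\begin{proof}[Proof of Proposition \ref{prop:kam}]
By \eqref{eq:smoothing}, the data $\cG_0=\RR^3$, $h_0=\mathsf S_{2\ga}h$ and $\Psi_0=\id$ are admissible, with $f_0=\mathsf S_{2\ga}f$. Moreover, $\norm{h_0-h}_4\leq C\ga^{297}$. We can thus apply Lemma \ref{lem:iter} indefinitely.

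The functions $h_n$ converge in $C^4$ to a function $h_*$, and $\norm{h_*-h_n}_4\leq Cr_n^{120}$. Since $\sum r_n^{118}$ is small, the chain rule bounds $D\Psi_n$ and $D^2\Psi_n$ on $\RR^3\times\TT^3$ by an absolute constant. It follows that $\norm{\Psi_{n+1}-\Psi_n}_1\leq Cr_n^{118}$. Hence $\Psi_n$ converges in $C^1$ to a symplectic map $\Psi$ with $\norm{\Psi-\id}_1\leq\ga$. Such a map is a diffeomorphism.

Suppose that $y$ satisfies \eqref{eq:dioph}. For $0<|k|\leq r_n^{-2}$,
\[
|k\cdot\nabla h_n(y)|\geq\ga\,r_n^{14}-Cr_n^{118}\geq\tfrac12r_n^{15}.
\]
So $y\in\cG_n$ for every $n$, and Cauchy's estimate gives $|df_n|\leq Cr_n^{180}$ on $\{y\}\times\TT^3$. Since $\Psi_n$ is symplectic, $X_{H_n}\circ\Psi_n=D\Psi_n\,X_{h_n+f_n}$. Also, $H_n\to H$ in $C^1$. In the limit we obtain the invariance equation
\[
X_H\big(\Psi(y,\te)\big)=D_\te\Psi(y,\te)\,\nabla h_*(y),\qquad\te\in\TT^3. \qedhere
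\]
\end{proof}

\subsection{Invariant tori of trapped particles}

\begin{proof}[Proof of Theorem \ref{thm:trapped}]
By compactness, it suffices to prove the theorem in a neighbourhood, independent of $\ep$, of one adiabatic torus $T_0$. We use Proposition \ref{prop:nf}. Choose concentric balls $D_0\Subset D_1\Subset D_2\Subset D$, with $D_1$ as in Lemma \ref{lem:nondeg}.

Multiply $h_\ep$ and $f_\ep$ by a fixed cutoff, supported in $D$ and equal to $1$ on $D_2$, and pass to the canonical actions
\[
y=(\ep I_1,\ I_2,\ \ep^{-1}I_3).
\]
We get a Hamiltonian $h+f$ on $\RR^3\times\TT^3$ with $\norm{f}_0\leq C\delta$ and $\norm{h}_{302}+\norm{f}_{302}\leq C\ep^{-p}$, where $p\geq5$ does not depend on $N$. Let $\ga=\delta^{1/202}$. In the smooth case we take $N\geq202(p+1)$. In both cases $\ga\leq\ep^{p+1}$, and Proposition \ref{prop:kam} applies.

Return to the variables $I$. The map $\Psi$ preserves Lebesgue measure and moves $I$ by at most $\ga/\ep\leq\ep$. Moreover,
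\[
\norm{h_*-\cE}_{C^4(D_2)}\leq C\ep+\ga\ep^{-4}\leq C\ep .
\]
We have $k\cdot\nabla_yh_*=\ell\cdot\nabla_Ih_*$ with $\ell=(k_1/\ep,k_2,\ep k_3)$, and $|\ell|\geq\ep$ for $k\neq0$. By Lemma \ref{lem:nondeg}, the set $\mathcal B$ of points of $D_1$ where \eqref{eq:dioph} fails satisfies
\[
\Leb\mathcal B\leq C\sum_{k\in\ZZ^3\setminus\{0\}}\Big(\frac{\ga}{\ep|k|^7}\Big)^{1/2}\leq C(\ga/\ep)^{1/2}.
\]

For $I\in D_1\setminus\mathcal B$, the torus $\Psi(\{I\}\times\TT^3)$ lies in $D_2\times\TT^3$, where the cutoff equals $1$. Its image under $\cN_\ep$ is therefore an invariant torus of \eqref{eq:lorentz}, with Diophantine linear flow. By Proposition \ref{prop:nf}$\,iii)$, on this image the invariants $(\mu,J,\Phi)$ differ from $I$ by at most $C\ep$. Thus every point of it satisfies conclusions $i)$ and $ii)$.

The points of $D_0\times\TT^3$ that lie on none of these tori belong to $\Psi(\mathcal B\times\TT^3)$, which has measure at most $C(\ga/\ep)^{1/2}$. The map $\cN_\ep$ preserves measure, and $\cN_\ep(D_0\times\TT^3)=\tilde\cN_\ep(D_0\times\TT^3)$ contains a fixed neighbourhood of $T_0$. In the smooth case the bound is $C\ep^{N/404-1/2}$, with $N$ arbitrarily large. In the analytic case it is at most $e^{-c/\ep}$, after decreasing $c$.
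\end{proof}

\subsection{Invariant tori of passing particles}

\begin{proof}[Proof of Theorem \ref{thm:passing}]
By compactness, we may work in the coordinates of Proposition \ref{prop:pass}. Add an action $y_3$ conjugate to $\te_3$, and put $y=(\ep^2\mu,\bpsi,y_3)$. The system becomes autonomous, with Hamiltonian $h+f$, where $h=y_3+P-\ep Q$.

Multiply $h$ and $f$ by a fixed cutoff in $(\mu,\bpsi,y_3)$, equal to $1$ near a closed box centred at $(\mu_0,\psi_0,0)$. Multiply $f$ also by a moderate cutoff in $\bpsi$, equal to $1$ within distance $\ep/2$ of $\cD$ and supported within distance $\ep$. For $N$ large, Proposition \ref{prop:kam} applies with $\ga=\ep^{N/202}\leq\ep^4$.

On the box, write $\nabla_yh_*=(w_1/\ep,w_2,w_3)$. As a function of $(\mu,\bpsi,y_3)$, the vector $w$ differs from $(-Q_\mu,\ \iota-\ep Q_{\bpsi},\ 1)$ by at most $C\ga$ in $C^1$. By Proposition \ref{prop:pass}$\,iv)$,
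\[
|Q_{\mu\bpsi}|\leq C(1+\ep^{1-3a}),\qquad \ep|Q_{\bpsi\bpsi}|\leq C(\ep+\ep^{2-4a}).
\]
Fix $y_3$. Since $a<1/2$, the map $(\mu,\bpsi)\mapsto(w_1/w_3,w_2/w_3)$ has bounded image and Jacobian matrix
\[
\begin{pmatrix}-\pd_\mu^2Q_0+o(1)&o(\ep^{-1/2})\\ o(\ep^{1/2})&\iota'+o(1)\end{pmatrix}.
\]
After conjugation by $\operatorname{diag}(\ep^{1/2},1)$, the off-diagonal entries tend to zero. The diagonal entries have constant signs and stay away from zero. So every average of this matrix over a segment has determinant at least $c$ in absolute value. In particular, the map is injective on the rectangle, and its inverse increases areas by a bounded factor.

If $k_1=k_2=0$, the inequality in \eqref{eq:dioph} holds. For any other $k$, it fails only if the image point lies in a strip of width $C\ga|k|^{-7}$. Hence the points of the box that violate \eqref{eq:dioph}, or have $\bpsi\notin\cD$, form a set of measure at most $C\ga+C\ep^a\leq C\ep^a$.

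The map $\Psi$ moves $\mu$ by at most $\ga\ep^{-2}$, and the other actions by at most $\ga$. For the remaining points of the box, the tori $\Psi(\{y\}\times\TT^3)$ therefore lie where both cutoffs equal $1$. As before, they fill the product of a smaller box with $\TT^3$ up to measure $C\ep^a$.

These tori are graphs over $\te$. Forgetting $y_3$ thus maps them onto embedded invariant tori in the level $|v|=1$. By Fubini's theorem, the projections fill $D'\times\TT^3$ up to measure $C\ep^a$, for a fixed rectangle $D'$. The conclusions now follow from Proposition \ref{prop:pass}$\,i)$.
\end{proof}

\subsection{Magnetic wells and the dipole}

\begin{proof}[Proof of Corollary \ref{cor:well}]
Along an arc of a field line in $\cW$, every critical point of $b$ is a non-degenerate minimum, so there is at most one. The lengths of these arcs are bounded. Otherwise, by compactness, $\cW$ would contain a half-line, along which $b$ is eventually monotone. Then $b$ would be constant on its limit set, which is a union of field lines in $\cW$, contrary to the hypothesis.

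It follows that if $x\in\cW$ and $b(x)<m<b_1$, then $x$ lies on a bounce segment with mirror value $m$. These segments correspond bijectively to the points of
\[
\Sigma_m=\{z\in\cW:\ \pd_sb(z)=0,\ b(z)<m\},
\]
which is an analytic surface transverse to $B$. On $\Sigma_m$ the function $j$ is analytic and satisfies $0<j\leq C\sqrt{m-b}$. Hence its level sets are compact.

If $j$ were constant on a component of $\Sigma_m$, that component would be a closed surface with the exact area form $\beta$, which is impossible. So the critical set of $j$ has zero area. By Sard's theorem, almost every point of $\Sigma_m$ lies on a regular level, and hence on a drift shell. The map $(x,v)\mapsto\sigma(x,v)$ is a submersion where $v\cdot B\neq0$. By Fubini's theorem, almost every point of $\cC$ is trapped.

Now take a compact set $K\subset\cC\cap\cT$ such that $\Leb(\cC\setminus K)$ is as small as we wish. The shells of the points of $K$ lie in $\cW\cap\{b\leq\max_Km\}$, which is a compact subset of the interior of $\cW$. Theorem \ref{thm:trapped}, applied to $K$, gives the last assertion.
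\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:dipole}]
Off the axis, the field lines of $B_0$ are the meridian curves $|x|=L\cos^2\lambda$, where $\lambda$ is the latitude. On them,
\[
b=L^{-3}g(\lambda),\qquad g(\lambda)=\frac{(1+3\sin^2\lambda)^{1/2}}{\cos^6\lambda}.
\]
The function $g$ tends to infinity at $\pm\pi/2$, and its only critical point is its minimum $g(0)=1$. So the bounce segments are parameterized by the longitude and by the pairs $(L,m)$ with $mL^3>1$. If $ds_1$ denotes arc length on the line $L=1$, then
\[
j=\frac L\pi\int\sqrt{2\,(m-L^{-3}g)_+}\ ds_1 .
\]
This function is independent of the longitude, and $\pd_Lj>0$. Thus every segment belongs to a drift shell. The only points that are not trapped are those on the axis, those with $v_\perp=0$, and those with $x_3=v\cdot B_0=0$. They form a null set.

The ends of a bounce segment are simple zeros of $m-b$, so the segment persists when the field is perturbed. The factorization $m-b=(s-s_-)(s_+-s)q$ shows that $j$ depends continuously, in the $C^1$ topology, on the field in the $C^3$ topology. Compact regular level curves persist under $C^1$-small perturbations. By compactness, $K$ is contained in the trapped set of every field close enough to $B_0$.
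\end{proof}

\appendix
\section{Compendium of exponents in the iterative lemma}\label{ap:exponents}

The table lists the sizes in Lemma \ref{lem:iter}, with $r=r_n$ and up to absolute constants.

\begin{center}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|l l l|}
\hline
Object & Size & Origin\\
\hline\hline
Widths in $\te$ and in $y$ & $r$ and $r^{20}$ & definition of $\cU_n$\\
Error $f_n$ & $r^{200}$ & \eqref{eq:admissible}\\
Lower bound for the divisors & $r^{16}$ & definition of $\cG_{n+1}$\\
Truncation $\tilde f$ & $r^{194}$ & $200-6$\\
Generator $\chi$ & $r^{178}$ & $194-16$\\
$\norm{h_{n+1}-h_n}_4$ & $r^{120}$ & $200-4\cdot20$\\
$\norm{\phi_n-\id}_2$ & $r^{118}$ & $178-3\cdot20$\\
Quadratic error & $r^{332}$ & $(178-20)+(194-20)$\\
Smoothing error & $r^{301}$ & \eqref{eq:smoothing} with $L=302$\\
Error $f_{n+1}$ & $r^{300}$ & $r_{n+1}=r^{3/2}$\\
\hline
\end{tabular}
\end{center}

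\end{document}
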